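\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}

\newtheorem{thrm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{exa}{Example}

\newcommand{\obs}{\medskip\noindent{\bf Remark. }}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\YM}{\mathcal{YM}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\nb}{\nabla}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{null}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ch}{ch}

\begin{document}

\title{A Min-Max Theorem for the Yang--Mills Functional}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
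We determine all min-max values of the Yang--Mills functional on the round
four-sphere for the stable unitary group. The width of a compact family of
connections is $8\pi^2$ times the least nullity of a bundle map representing
its Dirac index. In particular, families of charge zero with $m$ parameters can
be stably deformed down to the energy $16\pi^2\lfloor\sqrt{m/2}\rfloor$, and in
general no further. We illustrate the results with examples.
\vskip .6cm

\noindent 2020 {\it Mathematics Subject Classification}: Primary 58E15,
Secondary 53C07, 53C27, 58E05, 58J20.

\medskip

\noindent{\it Keywords:} Yang--Mills functional, Min-max values, Harmonic
spinors, Killing spinors.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

The Yang--Mills functional assigns to a unitary connection the square of the
$L^2$ norm of its curvature. On a bundle of charge $k$ over the round sphere
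$S^4$ it is bounded below by $8\pi^2|k|$, and the connections attaining this
bound are the {\it instantons}. The space of all framed connections of rank $r$
has the homotopy type of $\Omega^3U(r)$. Since the work of M.F. Atiyah and
J.D.S. Jones \cite{AJ} and of C.H. Taubes \cite{Ta88,Ta89}, a basic problem has
been to relate this topology to the functional. In terms of the calculus of
variations, one asks for the {\it min-max values}: how much energy is needed to
carry a given homotopy or cohomology class?

Over a Riemann surface the answer is provided by the Morse theory of Atiyah and
Bott \cite{AB}. In dimension four the functional is conformally invariant and
the Palais--Smale condition fails. Moreover, there are irreducible critical
points which are not minima \cite{SSU,SS}, and these have not been classified.

Exact results have therefore been confined to low energies. The instantons
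carry the topology of the whole space in a range of degrees growing with the
charge \cite{BHMM}, and as the rank tends to infinity their framed moduli space
acquires the homotopy type of $BU(|k|)$ \cite{Sa}. Following the gap theorem of
M. Gursky, C. Kelleher and J. Streets \cite{GKS}, A. Dayaprema and A. Waldron
\cite{DW} showed that the connections of energy less than $8\pi^2(|k|+2)$
retract onto the instantons. To our knowledge, no min-max value above this
level has been computed.

In this paper we solve the problem, at all levels, for the {\it stable} unitary
group. This means that a trivial summand may be added to the bundle before a
family is deformed. Theorems \ref{main} and \ref{schur} and Corollary
\ref{param} show the following:

\begin{enumerate}
\item The min-max value of a homotopy class of families equals $8\pi^2$ times
an integer, the {\it nullity} of its Dirac index. It is attained, and every
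optimal family contains the direct sum of an instanton and an anti-instanton at
its top level.
\item In charge $k$, the min-max value of the Schur class of a partition
$\lambda$ is the least of the numbers $8\pi^2(p+q)$ with $p-q=k$ and
$\lambda_{p+1}\le q$. This determines the value of every cohomology class.
\item The largest min-max value of a family with $m$ parameters is the greatest
of the numbers $8\pi^2(p+q)$ with $p-q=k$ and $2pq\le m$.
\end{enumerate}

\noindent Here $p$ and $q$ range over the non-negative integers. These numbers
form a non-linear spectrum in the sense of M. Gromov \cite{Gr}, and the third
statement may be compared with the computation of the widths of the round
two-sphere by O. Chodosh and C. Mantoulidis \cite{CM}.

We use neither a gradient flow nor an analysis of bubbling. Atiyah and Jones
observed that a topologically non-trivial family must contain connections with
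many harmonic spinors, cf. also \cite{Ko}. For the lower bound we show that
each harmonic spinor costs at least $8\pi^2$ of energy. The device of attaching
a matrix-valued potential to a space of solutions, so as to obtain an energy
bound proportional to its dimension, is due to H. Yan \cite{Ya}, who used a
non-linear potential for harmonic two-forms on Ricci-flat ALE spaces. Our
potential is the linear one which, for instantons, occurs in the inverse ADHM
construction \cite{CG}. For the upper bound we couple the connection defining
the Killing spinors of $S^4$ to a bundle map over the parameter space, in the
manner of Quillen's superconnections \cite{Qu}. The two bounds turn out to
coincide.

The lower bounds hold in every rank. The upper bounds need a large rank, and
the min-max values for a fixed group such as $SU(2)$ remain undetermined in
general.

\section{Families of connections}\label{sec:fam}

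Let $S^4$ be the unit sphere, of volume $8\pi^2/3$. We denote by
$e_1,\dots,e_4$ a local oriented orthonormal frame and sum over repeated
indices. Clifford multiplication on the spinor bundle
$\Sigma=\Sigma^+\oplus\Sigma^-$ satisfies $e_ie_j+e_je_i=-2\delta_{ij}$. The
summands are labelled so that anti-self-dual two-forms act trivially on
$\Sigma^+$. The curvature of $\Sigma$ is
\begin{equation}\label{eq:curv}
R^\Sigma_{ij}=-\tfrac14(e_ie_j-e_je_i);
\end{equation}
it is self-dual on $\Sigma^+$ and anti-self-dual on $\Sigma^-$.

Linear maps carry the Hilbert--Schmidt norm, and $|G|^2=\sum_{i<j}|G_{ij}|^2$
for a two-form $G$. For a unitary connection $A$ with curvature $F=F^++F^-$ on
a Hermitian bundle $E\to S^4$ we put
$$\YM(A)=\int_{S^4}|F|^2,\qquad n_\pm(A)=\dim_\C\ker D_A^\pm,$$
where $D_A^\pm$ is the twisted Dirac operator on $\Sigma^\pm\otimes E$. By the
index theorem the {\it charge} of $E$ is
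\begin{equation}\label{eq:index}
k=n_+(A)-n_-(A)=\frac1{8\pi^2}\int_{S^4}\left(|F^+|^2-|F^-|^2\right).
\end{equation}
For $E=\Sigma^\pm$, Equation (\ref{eq:curv}) gives $|F|^2=3$, so the energy is
$8\pi^2$ and the charge is $\pm1$. This agrees with
$\Sigma^+\otimes\Sigma^+\simeq(\Lambda^0\oplus\Lambda^+)\otimes\C$, whose
harmonic sections are the constants.

From now on $X$ is a connected finite CW complex. Hermitian bundles over
$X\times S^4$, and isomorphisms between them, are taken to be smooth along the
slices $\{x\}\times S^4$ and to depend continuously on $x$ in the $C^\infty$
topology. By approximation this is no restriction, see \cite{AS}.

\begin{defi}
A {\em family of connections} on a Hermitian bundle $E\to X\times S^4$ consists
of unitary connections $A_x$ over the slices, depending continuously on
$x\in X$ in the $C^\infty$ topology. The {\em width} of $E$ is
$$W(E)=\inf_{N,\,A}\ \max_{x\in X}\ \YM(A_x),$$
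where $N\ge0$ and $A$ runs through the families of connections on
$E\oplus\C^N$.
\end{defi}

\obs The families on a given bundle form an affine space, so $W(E)$ is the
min-max value of a stable homotopy class of families. Fix a point $o\in S^4$. A
family of rank $r$ which is trivialized over $X\times\{o\}$ is a map from $X$
to the space $\mathcal B_r\simeq\Omega^3U(r)$ of framed connections modulo
gauge equivalence. In this case $W(E)$ is the usual min-max value of its
homotopy class in $\mathcal B=\varinjlim\mathcal B_r$. Families without a
framing correspond to the equivariant setting of \cite{AB}.

\medskip

The operators $D^+_{A_x}$ have an index $\ind E\in K(X)$, which depends only on
$E$ and is additive \cite{AS}. We measure its size as follows.

\begin{defi}
A bundle map $T:V^+\to V^-$ between complex vector bundles over $X$
{\em represents} $\xi\in K(X)$ if $\xi=[V^+]-[V^-]$. The {\em nullity} of $\xi$
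is
$$\nul(\xi)=\min_T\ \max_{x\in X}\ (\dim\ker T_x+\dim\coker T_x),$$
the minimum being taken over all maps representing $\xi$.
\end{defi}

We need two standard facts about the index. Pull-backs from $X$ and from $S^4$
are omitted from the notation.

\begin{lem}\label{index}
Let $A$ be a family of connections on $E\to X\times S^4$.
\begin{enumerate}
\item The class $\ind E$ is represented by a map $T$ with
$\dim\ker T_x=n_+(A_x)$ and $\dim\coker T_x=n_-(A_x)$ for all $x$.
\item Let $E_o$ be the restriction of $E$ to $X\times\{o\}$ and let
$\beta=[\Sigma^+]-2$. Then $[\Sigma^-]=2-\beta$ and
$[E]=[E_o]+(\ind E)\,\beta$ in $K(X\times S^4)$.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness there is a continuous family of linear maps
$\rho_x:\C^N\to\Gamma(\Sigma^-\otimes E_x)$ such that
$(\psi,v)\mapsto D^+_{A_x}\psi+\rho_xv$ is onto for all $x$. The kernels of
these operators form a vector bundle $V^+$, and $\ind E=[V^+]-[\C^N]$ by
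definition. The projection $T(\psi,v)=v$ has the same kernel and cokernel as
$D^+_{A_x}$.

The index is a homomorphism on $\widetilde K(S^4)\simeq\Z$ which takes the
value $1$ on $\beta$ and the value $-1$ on $[\Sigma^-]-2$. So $\beta$ is a
generator and $[\Sigma^-]=2-\beta$. By Bott periodicity
$[E]=\xi_0+\xi_1\beta$ with $\xi_0,\xi_1\in K(X)$. Restricting to
$X\times\{o\}$ gives $\xi_0=[E_o]$. Taking the index, which is $K(X)$-linear
and vanishes on the trivial bundle, gives $\xi_1=\ind E$.
\end{proof}

In particular the index identifies $\mathcal B$, up to weak homotopy
equivalence, with $\Z\times BU$. The cohomology classes of a component of
$\mathcal B$ are thus the polynomials in the Chern classes of the index.

\section{The energy of harmonic spinors}\label{sec:harm}

The next result supplies the lower bound for the width.

\begin{thrm}\label{harm}
Every unitary connection $A$ on a Hermitian bundle $E\to S^4$ satisfies
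$\int|F^\pm|^2\ge8\pi^2n_\pm(A)$, and hence
\begin{equation}\label{eq:harm}
\YM(A)\ge8\pi^2\left(n_+(A)+n_-(A)\right).
\end{equation}
Equality holds in {\em (\ref{eq:harm})} if and only if $A$ is the orthogonal
direct sum of a self-dual and an anti-self-dual connection (either of which may
have rank zero).
\end{thrm}

A bound of this form with a worse constant follows from the
Cwikel--Lieb--Rozenblum inequality, and criteria for the existence of a single
harmonic spinor follow from the Kato and Sobolev inequalities, cf. \cite{FL}.
For our purpose the exact constant is needed for any number of spinors.

Reversing the orientation exchanges the signs, so we only treat $n=n_+(A)$, and
we assume $n\ge1$. The proof has three steps:
\begin{enumerate}
\item We define a matrix potential of the harmonic spinors and express $n$ as
an integral involving only this potential.
\item We bring in the curvature through the Lichnerowicz formula.
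\item An algebraic identity turns $\int|F^+|^2-8\pi^2n$ into a sum of squares.
\end{enumerate}

We regard a basis of $\ker D_A^+$ as the columns of a bundle map
$\Psi:U\to\Sigma^+\otimes E$, where $U=S^4\times\C^n$. Let $f$ be the Hermitian
matrix function which solves
$$-\Delta f+2f=\Psi^*\Psi,\qquad \Delta=\mathrm{div}\,\mathrm{grad}.$$
For a constant vector $v\ne0$, the function $v^*fv$ solves the same equation
with right-hand side $|\Psi v|^2$, which is non-negative and not identically
zero. By the strong maximum principle $f$ is positive definite everywhere.

We use $f$ as a Hermitian metric on $U$. From now on {\it all norms and
adjoints refer to this metric}. Thus $\Psi^\dagger=f^{-1}\Psi^*$ is the adjoint
of $\Psi$. We put
$$K=f^{-1}df,\qquad K^2=K_iK_i,\qquad C_{ij}=[K_i,K_j],\qquad
B=\Psi^\dagger\Psi.$$
The endomorphisms $K_i$ and $B$ are self-adjoint and $C_{ij}$ is skew-adjoint.
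The connection $d+\frac12K$ on $U$ is metric. We denote by $\nb$ this
connection, coupled to $A$ and to the Levi-Civita connection. The identity
$dK+K\wedge K=0$ and the equation for $f$ give
\begin{equation}\label{eq:struct}
\nb_iK_j=\nb_jK_i,\qquad R^U_{ij}=-\tfrac14C_{ij},\qquad \nb_iK_i=2-B-K^2.
\end{equation}
Consider the symmetric tensors with self-adjoint values
$$Q_{ij}=\tfrac12(K_iK_j+K_jK_i)-\tfrac12K^2\delta_{ij},\qquad
P_{ij}=\tfrac12\delta_{ij}-\nb_iK_j+Q_{ij}.$$
We have $Q_{ii}=-K^2$, hence $P_{ii}=B$, and we write
$P^\circ_{ij}=P_{ij}-\frac14B\delta_{ij}$. For $n=1$, the tensor $P$ is the
Schouten tensor of the round metric multiplied by $f^2$, and the next lemma is
the Gauss--Bonnet formula.

\begin{lem}\label{gb}
$\displaystyle\int_{S^4}\left(\tfrac34|B|^2-|P^\circ|^2-|C|^2\right)=8\pi^2n.$
\end{lem}

\begin{proof}
Let $\fq(S,S')=\tr(S_{ii}S'_{jj}-S_{ij}S'_{ij})$, so that
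$\fq(P,P)=\frac34|B|^2-|P^\circ|^2$. We expand $\fq(P,P)$ bilinearly. First,
$$\fq(\tfrac12\delta,\tfrac12\delta)=3n,\qquad
2\,\fq(\tfrac12\delta,Q)=-3\tr K^2.$$
Two of the mixed terms are divergences. Indeed, by the symmetry of $\nb K$,
\begin{align*}
\fq(\tfrac12\delta,\nb K)&=\tfrac32\nb_i\tr K_i,\\
\fq(\nb K,Q)&=-\tfrac12\tr\left((\nb_iK_i)K^2+2(\nb_iK_j)K_iK_j\right)
=-\tfrac12\nb_i\tr(K_iK^2).
\end{align*}
Integration by parts, the Ricci identity and (\ref{eq:struct}) yield
\begin{align*}
\int\fq(\nb K,\nb K)&=\int\tr\left(K_j(\nb_i\nb_j-\nb_j\nb_i)K_i\right)\\
&=\int\left(3\tr K^2+\tr(R^U_{ij}C_{ij})\right)
=\int\left(3\tr K^2+\tfrac12|C|^2\right).
\end{align*}
Finally,
$$\fq(Q,Q)=\tfrac12\tr\left(K^2K^2-K_iK_jK_iK_j\right)=\tfrac12|C|^2.$$
Adding up, we obtain $\int\fq(P,P)=8\pi^2n+\int|C|^2$.
\end{proof}

On $\Sigma^+$ we have $e_1e_2=e_3e_4$, $e_1e_3=e_4e_2$ and $e_1e_4=e_2e_3$. The
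maps $\sigma_a=\sqrt{-1}\,e_1e_{a+1}$, $a=1,2,3$, are anticommuting
self-adjoint involutions of $\Sigma^+$. To a two-form $G$ with skew-adjoint
values we attach the self-adjoint endomorphisms
$$(G_1,G_2,G_3)=\sqrt{-1}\,(G_{12}+G_{34},\ G_{13}+G_{42},\ G_{14}+G_{23}).$$
Then $\sum_a|G_a|^2=2|G^+|^2$, and on $\Sigma^+$
\begin{equation}\label{eq:cliff}
\sum_{i<j}e_ie_j\otimes G_{ij}=-\sigma_a\otimes G_a.
\end{equation}
Let $\Psi_1,\Psi_2:U\to E$ be the components of $\Psi$ in a unitary frame of
$\Sigma^+$. We define self-adjoint endomorphisms of $U$, respectively of $E$,
by
$$\mu_a=(\sigma_a)_{st}\Psi_s^\dagger\Psi_t,\qquad
\nu_a=(\sigma_a)_{st}\Psi_t\Psi_s^\dagger,$$
and we abbreviate $\langle C,\mu\rangle=\tr(C_a\mu_a)$ and
$\langle F,\nu\rangle=\tr(F_a\nu_a)$. Put
$$Z=e_i\Psi K_i,\qquad \Theta_i=\nb_i\Psi-\tfrac32\Psi K_i-\tfrac12e_iZ.$$
For $n=1$, the tensor $\Theta$ is, up to a conformal weight, the twistor
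operator of the rescaled metric applied to the rescaled spinor.

\begin{lem}\label{lich}
$\displaystyle\int_{S^4}|\Theta|^2=\int_{S^4}\left(\langle F,\nu\rangle+
\langle C,\mu\rangle-\tfrac32|B|^2\right).$
\end{lem}

\begin{proof}
The derivative $\nb\Psi$ is the derivative of the columns of $\Psi$ minus
$\frac12\Psi K$. As the columns are harmonic, $e_i\nb_i\Psi=-\frac12Z$. The
curvature of $E\otimes U^*$ acts by
$\Psi\mapsto F_{ij}\Psi+\frac14\Psi C_{ij}$. By (\ref{eq:cliff}) the
Lichnerowicz formula therefore reads
\begin{equation}\label{eq:l1}
\int\left(|\nb\Psi|^2+3|\Psi|^2\right)=\int\left(\tfrac14|Z|^2+
\langle F,\nu\rangle+\tfrac14\langle C,\mu\rangle\right).
\end{equation}
Integrating $\nb_i\tr(BK_i)$ and using (\ref{eq:struct}), we get
\begin{equation}\label{eq:l2}
2\int\re\langle\nb\Psi,\Psi K\rangle=\int\left(|B|^2+|\Psi K|^2-2|\Psi|^2\right).
\end{equation}
Moreover, pointwise,
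\begin{equation}\label{eq:l3}
|Z|^2=|\Psi K|^2+\sum_{i<j}\langle e_ie_j\Psi C_{ij},\Psi\rangle
=|\Psi K|^2-\langle C,\mu\rangle.
\end{equation}
Since $e_i\Theta_i=0$, we have
$|\Theta|^2+|Z|^2=|\nb\Psi-\frac32\Psi K|^2$. By (\ref{eq:l2}) the integral of
this expression is
$$\int\left(|\nb\Psi|^2+3|\Psi|^2-\tfrac32|B|^2+\tfrac34|\Psi K|^2\right).$$
Inserting (\ref{eq:l1}) and (\ref{eq:l3}), the terms $|Z|^2$ cancel and the
claim follows.
\end{proof}

\begin{lem}\label{alg}
At every point we have
$$\sum_a\left(2|\nu_a|^2+|\mu_a|^2\right)=3|B|^2,\qquad \sum_a|C_a|^2=|C|^2.$$
\end{lem}

\begin{proof}
Put $y=\tr(\Psi_s^\dagger\Psi_t\Psi_t^\dagger\Psi_s)$. The Fierz identity
$(\sigma_a)_{st}(\sigma_a)_{uv}=2\delta_{sv}\delta_{tu}-\delta_{st}\delta_{uv}$
gives $\sum_a|\mu_a|^2=2y-|B|^2$ and $\sum_a|\nu_a|^2=2|B|^2-y$, whence the
first formula. The difference $|C^+|^2-|C^-|^2$ is a multiple of
$\tr(K\wedge K\wedge K\wedge K)$. This vanishes, because a cyclic permutation
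of four letters is odd. So $2|C^+|^2=|C|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harm}]
By Lemma \ref{alg},
\begin{multline*}
\sum_a\left(\tfrac12|F_a-\nu_a|^2+\tfrac14|\mu_a-2C_a|^2\right)\\
=|F^+|^2+\tfrac34|B|^2+|C|^2-\langle F,\nu\rangle-\langle C,\mu\rangle.
\end{multline*}
We add $|\Theta|^2+|P^\circ|^2$ and integrate. Lemmas \ref{lich} and \ref{gb}
give
\begin{multline}\label{eq:sos}
\int|F^+|^2-8\pi^2n\\
=\int\Big(\sum_a\left(\tfrac12|F_a-\nu_a|^2+\tfrac14|\mu_a-2C_a|^2\right)
+|\Theta|^2+|P^\circ|^2\Big).
\end{multline}
This proves the inequalities. They imply $n_-=0$ for a self-dual connection and
$n_+=0$ for an anti-self-dual one. By (\ref{eq:index}), equality holds for such
connections and for their direct sums.

Conversely, suppose that equality holds. If $n_+(A)=0$ then $F^+=0$ and we are
done. Otherwise (\ref{eq:sos}) shows that $F_a=\nu_a$, $\Theta=0$ and
$P^\circ=0$. Let $\be$ be the skew $4\times4$ matrix with entries
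$\be_{ij}=e_ie_j+\delta_{ij}\in\End(\Sigma^+)$. The Clifford relations give
$\be^2+2\be=3$. With $M=1+\frac12\be$, the equation $\Theta=0$ becomes
\begin{equation}\label{eq:tw}
\nb_i\Psi=M_{ij}\Psi K_j.
\end{equation}
Let $E_+\subset E$ be the sum of the images of $\Psi_1$ and $\Psi_2$. If $w$ is
a parallel section of $E$ along a curve, then by (\ref{eq:tw}) the contraction
$(1\otimes w^\dagger)\Psi$ solves a homogeneous linear ODE. It vanishes along
the whole curve if it does so at one point. Hence $E_+$ is a parallel
subbundle. On its orthogonal complement $\nu_a=0$, so $F^+=0$ there.

It remains to show that $F^-=0$ on $E_+$. Let $\eta$ be an anti-self-dual skew
matrix. The Ricci identity gives
\begin{equation}\label{eq:ric}
\eta_{li}\nb_l\nb_i\Psi=\tfrac12\eta_{li}F_{li}\Psi+\tfrac14\eta_{li}\Psi K_lK_i.
\end{equation}
On the other hand, differentiating (\ref{eq:tw}), we have
$$\nb_l\nb_i\Psi=M_{ij}M_{lm}\Psi K_mK_j+M_{ij}\Psi\nb_lK_j.$$
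The condition $P^\circ=0$ says that
$\nb_lK_j=\frac12(K_lK_j+K_jK_l)+H\delta_{lj}$ for some endomorphism $H$. Since
$\be$ is self-dual in its matrix indices, it commutes with $\eta$, and
$\eta\be$ is symmetric and trace-free. So $H$ drops out after contraction with
$\eta$, and
\begin{align*}
\eta_{li}\nb_l\nb_i\Psi
&=\left(-\eta(1-\tfrac12\be)(1+\tfrac12\be)+\tfrac12\eta\be\right)_{jm}\Psi K_mK_j\\
&=\tfrac14\eta_{mj}\Psi K_mK_j.
\end{align*}
Comparison with (\ref{eq:ric}) yields $\eta_{li}F_{li}\Psi=0$ for all $\eta$,
as required.
\end{proof}

\section{Killing spinors and families of small energy}\label{sec:kill}

The Killing spinors of $S^4$ with Killing number $-\frac12$ are the parallel
sections of the connection $\nb_i+\frac12e_i$ on $\Sigma$. This connection is
flat, cf. \cite{BFGK}. The connections $\nb_i+\frac s2e_i$, $0\le s\le1$, thus
join the sum of the instanton $\Sigma^+$ and the anti-instanton $\Sigma^-$ to a
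trivial connection. We now let a bundle map over $X$ play the role of the
number $s$.

Given a map $T:V^+\to V^-$ of Hermitian bundles over $X$, we write
$$\bT=\begin{pmatrix}0&T^*\\ T&0\end{pmatrix}\quad\mbox{on}\quad
V=V^+\oplus V^-.$$
Note that $\dim\ker\bT_x=\dim\ker T_x+\dim\coker T_x$.

\begin{lem}\label{super}
The formula $\nb_i+\frac12\bT_x\otimes e_i$ defines a family of connections
$A^T$ on
$$E^T=(V^+\otimes\Sigma^+)\oplus(V^-\otimes\Sigma^-)\to X\times S^4,$$
and
$$\YM(A^T_x)=8\pi^2\tr\left((1-\bT_x^2)^2\right).$$
\end{lem}

\begin{proof}
The map $\bT_x$ is odd and self-adjoint, and $e_i$ is odd and skew-adjoint.
Their tensor product is therefore skew-adjoint and preserves the even part
$E^T$ of $V\otimes\Sigma$. Clifford multiplication is parallel, so by
(\ref{eq:curv}) the curvature is
$$1\otimes R^\Sigma_{ij}+\tfrac14\bT_x^2\otimes(e_ie_j-e_je_i)
=(1-\bT_x^2)\otimes R^\Sigma_{ij}.$$
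The endomorphism $1-\bT_x^2$ preserves $V_x^\pm$, and each of $\Sigma^\pm$ has
energy $8\pi^2$.
\end{proof}

\begin{prop}\label{upper}
For every Hermitian bundle $E\to X\times S^4$ there are $N\ge0$ and a family of
connections $A$ on $E\oplus\C^N$ such that
$\YM(A_x)\le8\pi^2\nul(\ind E)$ for all $x\in X$.
\end{prop}

\begin{proof}
Let $\ell=\nul(\ind E)$. Choose $T$ representing $\ind E$ with
$\dim\ker\bT_x\le\ell$ everywhere. Adding the identity of a trivial bundle, we
may assume that $V$ has rank greater than $\ell$. The $(\ell+1)$-st smallest
eigenvalue of $\bT_x^2$ is a positive continuous function on $X$, so it is at
least $\varepsilon^2$ for some $\varepsilon>0$.

We replace $\bT$ by $\chi(\bT)$, where
$\chi(s)=\max\{-1,\min\{1,s/\varepsilon\}\}$. As $\chi$ is continuous and odd,
this is again a continuous, odd, self-adjoint endomorphism of $V$. Now
$0\le1-\bT_x^2\le1$, and $1-\bT_x^2$ has rank at most $\ell$. Lemma \ref{super}
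gives $\YM(A^T_x)\le8\pi^2\ell$.

By Lemma \ref{index} we have $[E^T]=2[V]+(\ind E)\beta$, so
$[E]-[E^T]=[E_o]-2[V]$ comes from $K(X)$. Hence there are a bundle $V'$ over
$X$ and an isomorphism
$$E\oplus\C^N\simeq E^T\oplus V'$$
for some $N$. By polar decomposition it can be chosen unitary. On $V'$ we use
the trivial connection along each slice, which adds no energy.
\end{proof}

\section{Main results}\label{sec:main}

\begin{thrm}\label{main}
For every Hermitian bundle $E\to X\times S^4$ we have
$$W(E)=8\pi^2\nul(\ind E),$$
and the infimum defining $W(E)$ is attained. Every family which attains it
contains a connection of energy $W(E)$ which is the direct sum of a self-dual
and an anti-self-dual connection.
\end{thrm}

\begin{proof}
Let $A$ be a family on $E\oplus\C^N$. Its index is $\ind E$. By Lemma
\ref{index} and the definition of the nullity, there is a point $x$ with
$n_+(A_x)+n_-(A_x)\ge\nul(\ind E)$. Theorem \ref{harm} gives
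$\YM(A_x)\ge8\pi^2\nul(\ind E)$, and Proposition \ref{upper} provides a family
which does not exceed this value. If $A$ is any such family, then at the point
$x$ equality holds in (\ref{eq:harm}), and $A_x$ splits as claimed.
\end{proof}

\begin{cor}
The width of a bundle of charge $k$ is of the form $8\pi^2(|k|+2j)$, with an
integer $j\ge0$.
\end{cor}

We turn to cohomology classes, with coefficients in a ring $\kk$ which is $\Z$
or a field. For $\xi\in K(X)$ and a partition
$\lambda=(\lambda_1\ge\lambda_2\ge\dots)$, define $h_j(\xi)$ and the
{\it Schur class} $s_\lambda(\xi)\in H^{2|\lambda|}(X;\kk)$ by
$$\sum_jh_j(\xi)t^j=\Big(\sum_j(-1)^jc_j(\xi)t^j\Big)^{-1},\qquad
s_\lambda(\xi)=\det\left(h_{\lambda_i-i+j}(\xi)\right).$$
The classes $s_\lambda$ form a basis of $H^*(BU;\kk)$, see \cite[I.3]{Ma}.

\begin{defi}
The {\em width in charge $k$} of a non-zero class $c\in H^*(BU;\kk)$ is the
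infimum $W_k(c)$ of $\max_x\YM(A_x)$ over all $X$ and all families of
connections on bundles $E\to X\times S^4$ of charge $k$ with $c(\ind E)\ne0$.
\end{defi}

\begin{thrm}\label{schur}
Let $c=\sum a_\lambda s_\lambda$ be a non-zero class. Then
$W_k(c)=8\pi^2(p+q)$, where $p,q\ge0$ are the least integers with $p-q=k$ such
that $\lambda_{p+1}\le q$ for some $\lambda$ with $a_\lambda\ne0$.
\end{thrm}

The two lemmas needed here are known: the first is the topological form of a
theorem of P. Pragacz \cite{Pr} on degeneracy loci, and the second goes back to
A. Berele and A. Regev \cite{BR}. We include their short proofs.

\begin{lem}\label{vanish}
Let $\xi\in K(X)$ have rank $p-q$ and $\nul(\xi)\le p+q$, where $p,q\ge0$. Then
$s_\lambda(\xi)=0$ whenever $\lambda_{p+1}>q$.
\end{lem}

\begin{proof}
Represent $\xi$ by $T:V^+\to V^-$ with $\dim\ker T_x\le p$ everywhere. Let
$a$ and $b$ be the ranks of $V^+$ and $V^-$, so that $a-b=p-q$. Adding the
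identity of a trivial bundle, we may assume that $\lambda$ has at most $a$
parts; in particular $a>p$. For $d\ge0$ consider the polynomial
$$g_d(z)=\sum_{j=0}^d(-1)^jc_j(V^-)z^{d-j}.$$
It is divisible by $g_b(z)$ if $d\ge b$.

Let $\pi$ be the projection of the bundle of complete flags
$S_1\subset\dots\subset S_a$ in $V^+$, and let $z_i=c_1(S_i/S_{i-1})$. Up to
sign, the Gysin map $\pi_*$ antisymmetrizes a polynomial in the $z_i$ and
divides by the Vandermonde determinant. By the Jacobi--Trudi formula
\cite[I.3]{Ma},
$$\pi_*\left(z_1^{d_1}\cdots z_a^{d_a}\right)
=\pm\det\left(h_{d_i-a+j}(V^+)\right)_{1\le i,j\le a},$$
with a sign that depends only on $a$. We have
$h_d(\xi)=\sum_j(-1)^jc_j(V^-)h_{d-j}(V^+)$, and the determinant is linear in
each row. Therefore
$$s_\lambda(\xi)=\pm\pi_*\Big(\prod_{i=1}^ag_{\lambda_i+a-i}(z_i)\Big).$$
For $i\le p+1$ we have $\lambda_i+a-i\ge q+a-p=b$. So the product is divisible
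by $\prod_{i\le p+1}g_b(z_i)$, which is, up to sign, the Euler class of
$\Hom(S_{p+1},V^-)$. The restriction of $T$ to $S_{p+1}$ is a section of this
bundle without zeros, so the Euler class vanishes.
\end{proof}

Let $G_{p,q}=\mathrm{Gr}_p(\C^L)\times\mathrm{Gr}_q(\C^L)$, let $S^+$ and $S^-$
be the tautological bundles of the two factors, and put
$\xi_{p,q}=[S^+]-[S^-]$. The zero map shows that $\nul(\xi_{p,q})\le p+q$.

\begin{lem}\label{indep}
In any given degree, and for $L$ large, the classes $s_\lambda(\xi_{p,q})$ with
$\lambda_{p+1}\le q$ are linearly independent over $\kk$.
\end{lem}

\begin{proof}
For $L$ large, the products $s_\alpha(S^+)s_\gamma(S^-)$, where $\alpha$ has at
most $p$ parts and $\gamma$ at most $q$ parts, form a basis of the cohomology
in the given degree. Denoting conjugate partitions by a prime, we have
\cite[I.5]{Ma}
$$s_\lambda(\xi_{p,q})=\sum_{\alpha\subset\lambda}(-1)^{|\lambda|-|\alpha|}
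s_\alpha(S^+)\,s_{\lambda'/\alpha'}(S^-).$$
Only partitions $\alpha$ with at most $p$ parts contribute. The term of highest
degree in the first factor is thus $\pm s_\alpha(S^+)s_\gamma(S^-)$, with
$\alpha=(\lambda_1,\dots,\lambda_p)$ and
$\gamma=(\lambda_{p+1},\lambda_{p+2},\dots)'$. If $\lambda_{p+1}\le q$, this is
a basis element up to sign, and it determines $\lambda$. The independence
follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{schur}]
Let $E$ have charge $k$ and $c(\ind E)\ne0$. Write $\nul(\ind E)=p'+q'$ with
$p',q'\ge0$ and $p'-q'=k$. By Lemma \ref{vanish}, some $\lambda$ with
$a_\lambda\ne0$ satisfies $\lambda_{p'+1}\le q'$. Hence $p'+q'\ge p+q$, and
Theorem \ref{main} gives $W_k(c)\ge8\pi^2(p+q)$.

Conversely, Lemmas \ref{vanish} and \ref{indep} show that $c(\xi_{p,q})\ne0$
for $L$ large. The bundle
\begin{equation}\label{eq:model}
E_{p,q}=(S^+\otimes\Sigma^+)\oplus(S^-\otimes\Sigma^-)\to G_{p,q}\times S^4
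\end{equation}
has index $\xi_{p,q}$. Lemma \ref{super}, with $T=0$, provides a family on it
of constant energy $8\pi^2(p+q)$.
\end{proof}

\obs The bundle (\ref{eq:model}) has rank $2(p+q)$. For families without a
framing, the value $W_k(c)$ is therefore already exact for the group $U(r)$ as
soon as $r\ge2(p+q)$.

\begin{cor}\label{param}
The largest width of a bundle $E\to X\times S^4$ of charge $k$ with
$\dim X\le m$ is
$$8\pi^2\max\{p+q\ |\ p,q\ge0,\ p-q=k,\ 2pq\le m\}.$$
For $k=0$ this is $16\pi^2\lfloor\sqrt{m/2}\rfloor$.
\end{cor}

\begin{proof}
Let $(p,q)$ realize the maximum, so that $m<d:=2(p+1)(q+1)$. Write
$\ind E=[V^+]-[V^-]$. In $\Hom(V_x^+,V_x^-)$, the maps whose kernel has
dimension greater than $p$ form an algebraic subset which is empty or of real
codimension $d$. Its complement is $(d-2)$-connected. As $\dim X\le d-1$,
obstruction theory yields a section $T$ of the bundle of these complements. So
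$\nul(\ind E)\le p+q$, and $W(E)\le8\pi^2(p+q)$ by Theorem \ref{main}.

If $pq=0$, then $p+q=|k|$ and equality holds by (\ref{eq:index}). Otherwise let
$\lambda$ consist of $p$ parts equal to $q$, and restrict $E_{p,q}$ to the
$2pq$-skeleton of $G_{p,q}$. The class $s_\lambda(\xi_{p,q})$ has degree $2pq$,
so by Lemma \ref{indep} it is non-zero on this skeleton. Since $\lambda_p>q-1$,
Lemma \ref{vanish} shows that the nullity of the index exceeds $p+q-2$. By
parity it is at least $p+q$.
\end{proof}

\section{Examples}\label{sec:ex}

\begin{exa}\rm
Let $X=S^2$ be the closed unit disc with its boundary collapsed to a point. Let
$V^+$ be the trivial line bundle, and let $V^-$ be obtained from the trivial
line bundle over the disc by identifying the fibres over the boundary by means
of the section $z$. Multiplication by $z$ defines a map $T:V^+\to V^-$, and the
family of Lemma \ref{super} has the energy
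$$\YM(A^T_z)=16\pi^2(1-|z|^2)^2.$$
It is flat on the boundary and equals $\Sigma^+\oplus\Sigma^-$ at the centre.
Its index has non-zero first Chern class, so the family is optimal. Thus the
generator of the second homotopy group of $\mathcal B$ in charge zero has width
$16\pi^2$. In this case the lower bound also follows from \cite{DW}.
\end{exa}

\begin{exa}\rm
In charge zero, Theorem \ref{schur} says that $W_0(s_\lambda)$ is $16\pi^2$
times the side of the largest square contained in the Young diagram of
$\lambda$. Every Chern class $c_j$, $j\ge1$, corresponds to a single column and
has width $16\pi^2$. The first class of larger width occurs in degree eight:
$$W_0(c_2^2-c_1c_3)=W_0(s_{(2,2)})=32\pi^2.$$
The level $16\pi^2q$ is first needed in degree $2q^2$.
\end{exa}

\begin{exa}\rm
In charge $k>0$, the class $s_\lambda$ has the minimal width $8\pi^2k$ if and
only if $\lambda$ has at most $k$ parts. These classes form a basis of
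$H^*(BU(k))$, in agreement with the description of the instanton moduli space
in \cite{Sa}. The level $8\pi^2(k+2q)$ is first needed in degree $2q(k+q)$.
\end{exa}

\begin{exa}\rm
Consider framed families of rank three and charge zero, and rational
coefficients. The Chern classes of $E$ are multiples of the generator of
$H^4(S^4)$, so their products vanish. Hence $\ch_j(E)=0$ for $j>3$, and the
index theorem for families \cite{AS} gives $\ch_j(\ind E)=0$ for $j\ge2$. It
follows that $h_j(\ind E)=c_1(\ind E)^j/j!$. Each $s_\lambda(\ind E)$ is then a
positive multiple of $c_1(\ind E)^{|\lambda|}$, see \cite[I.3]{Ma}. Taking for
$\lambda$ a square, we see that every such family with $c_1(\ind E)^d\ne0$
contains a connection of energy at least $16\pi^2\lfloor\sqrt d\rfloor$.
\end{exa}

\obs The last example concerns a fixed rank, where the construction of Section
\ref{sec:kill} is not available. We do not know the exact min-max values in
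that case.

\end{document}
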